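\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bfj}{{\mathbf j}}
\newcommand{\bfl}{{\mathbf l}}
\newcommand{\fa}{{\mathfrak a}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}

\begin{document}

\title[Best constants for multilinear Radon-like transforms]{Best constants and extremizers for multilinear Radon-like transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $L^p$ improving inequalities for $k$-linear Radon-like transforms with one-dimensional fibres have extremizers. This holds in the interior of the Newton polytope, and also for scale-invariant inequalities on Carnot groups of arbitrary step. For smooth equiregular data and exponents interior to the critical facet, we show that the local best constant converges to that of the tangent group. This is a curved counterpart of the nonlinear Brascamp--Lieb theorem of Bennett, Bez, Buschenhenke, Cowling and Flock.
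\end{abstract}

\maketitle

\section{Introduction}

Given smooth submersions $\pi_1,\dots,\pi_k:\R^n\to\R^{n-1}$ and a bounded weight $a\ge0$ supported near the origin, consider
\[
S_a(f_1,\dots,f_k)=\int\prod_{j=1}^k f_j(\pi_j(x))\,a(x)\,dx .
\]
Fix exponents $1<p_j<\infty$ with $\sum p_j^{-1}>1$, and let $\|S_a\|$ be the least constant in
\begin{equation}\label{main}
S_a(f_1,\dots,f_k)\le\|S_a\|\prod_j\|f_j\|_{L^{p_j}}.
\end{equation}
Tao and Wright \cite{TW} for $k=2$, and Stovall \cite{St} for all $k$, determined up to endpoints when $\|S_a\|$ is finite. We ask whether it is attained, and what its value is for a weight of small support.

In the absence of curvature, both questions have good answers. Simple linear Brascamp--Lieb data have extremizers \cite{BCCT}. For a nonlinear perturbation of data with finite constant, the local constant tends to the linear one \cite{BBBCF}. These results exploit the special role of Gaussians. They give no information when \eqref{main} depends on curvature, since the linearized constant is then infinite.

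Here we prove results of both kinds in the curved case, with a nilpotent group in place of the linearization. Two losses of compactness must be excluded. The first is oscillation. For $k\ge3$ the form need not be weakly continuous, and we replace weak continuity by a one-sided inequality, proved with entropy. The second is splitting between distant points or scales. We control this by the method of refinements \cite{CCC} and an induction on scales whose total loss is bounded.

We do not identify the extremizers. Nor do we settle the endpoint conjecture of \cite{TW} for general smooth data, since Theorem~\ref{T:local} treats only the interior of one facet.

{\bf Notation.} Sets are Borel and functions are nonnegative. We put
\[
c_j=p_j^{-1},\qquad b_j=\frac{c_j}{|c|-1},\qquad\text{so that}\qquad c_j=\frac{b_j}{|b|-1}.
\]
Here $|\cdot|$ is the $\ell^1$ norm on $\R^k$, and $\delta^b=\prod\delta_j^{b_j}$. Constants implicit in $\lesssim$ and $\sim$, large constants $C$ and small constants $\sigma$ may depend on the $\pi_j$ and on $b$. A sequence $f^\nu=(f_1^\nu,\dots,f_k^\nu)$ is \emph{extremizing} if $\|f^\nu_j\|_{p_j}=1$ and $S_a(f^\nu)\to\|S_a\|$.

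\section{Vector fields, tangent groups and statement of results}

Let $X_j$ be the vector field tangent to the fibres of $\pi_j$, normalized so that $dx=dt\,dy$, where $y=\pi_j(x)$ and $t$ is the time of its flow. For a word $w$ in the letters $1,\dots,k$, define $X_{(w,j)}=[X_w,X_j]$, and let $\deg w\in\mathbb Z^k$ count the letters of $w$. The degree of an $n$-tuple $I$ of words is the sum of their degrees, and $\lambda_I$ is the determinant of the corresponding fields. The Newton polytope is
\[
P=\operatorname{conv}\{\deg I:\lambda_I(0)\ne0\}+[0,\infty)^k .
\]
By \cite[Theorem 3]{St}, $\|S_a\|<\infty$ if $b$ is interior to $P$ and the support of $a$ is sufficiently close to $0$.

\begin{theorem}\label{T:int}
Let $b$ be interior to $P$, and let $a\neq0$ be supported sufficiently close to $0$. Then every extremizing sequence for \eqref{main} has a subsequence converging in $\prod L^{p_j}$ to an extremizer.
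\end{theorem}

We turn to the boundary of $P$. Let $G$ be a Carnot group of dimension $n$ and homogeneous dimension $Q$, with a fixed Haar measure. Let $X_1,\dots,X_k$ be left-invariant fields spanning the first layer; they need not be independent. Let $\pi_j:G\to G/\exp(\R X_j)$ be the quotient map, and give the target the measure for which $dx=dt\,dy$. Let $A(G)$ be the best constant in
\begin{equation}\label{group}
\int_G\prod_j f_j(\pi_j(x))\,dx\le A(G)\prod_j\|f_j\|_{L^{p_j}} .
\end{equation}
Every basis of the Lie algebra consisting of fields $X_w$ has total degree $Q$. Let $F(G)\subset\{|v|=Q\}$ be the convex hull of the degrees of these bases.

Let $D$ be the group of those $\delta\in(0,\infty)^k$ for which $X_j\mapsto\delta_jX_j$ extends to an automorphism of $G$. If $b\in F(G)$, this automorphism multiplies Haar measure by $\delta^b$ and the measure on the $j$-th quotient by $\delta^b/\delta_j$. Hence $D$ and the left translations induce isometries of the spaces $L^{p_j}$ which preserve the form in \eqref{group}. We call these \emph{symmetries}.

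\begin{theorem}\label{T:group}
Suppose that no $X_j$ is central and that $b$ lies in the relative interior of $F(G)$. Then $A(G)$ is finite and attained. Every extremizing sequence has a subsequence which, after the application of symmetries, converges in $\prod L^{p_j}$.
\end{theorem}

The polytope $F(G)$ may have any dimension. It is a single point for a free nilpotent group with its free generators. Some hypothesis on the centre is needed, since the extremizers of the Euclidean Loomis--Whitney inequality involve arbitrary functions of one variable.

Now suppose that the fields $X_j$ on $\R^n$ satisfy H\"ormander's condition and are \emph{equiregular}. This means that for each $l$, the span of the $X_w$ with $w$ of length at most $l$ has constant dimension near $0$. Choose $I=(w_1,\dots,w_n)$ adapted to this filtration, write $|w|$ for length, and put
\[
\Phi_{x,r}(u)=\exp\Big(\sum_l r^{|w_l|}u_lX_{w_l}\Big)(x),\qquad Q=\sum_l|w_l|.
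\]
We use the standard nilpotent approximation theorem \cite{Bel,Jean}. It says that the fields $\Phi_{x,r}^*(rX_j)$ extend to $r=0$, smoothly in $(x,r,u)$. At $r=0$ they are left-invariant fields spanning the first layer of a Carnot group $G_x$, written in exponential coordinates. We give $G_x$ the Haar measure $|\lambda_I(x)|\,du$.

\begin{theorem}\label{T:local}
Let the $\pi_j$ be smooth and equiregular at $0$. Suppose that no generator of $G_0$ is central, that $F(G_0)$ has dimension $k-1$, and that $b$ lies in its relative interior. Then
\[
\lim_{r\to0}\big\|S_{\mathbf 1_{\{|x|<r\}}}\big\|=A(G_0).
\]
\end{theorem}

Here $F(G_0)$ is a facet of $P$, so these are endpoint inequalities. The tangent groups also describe the only way in which compactness can fail for them.

\begin{theorem}\label{T:thr}
Under the hypotheses of Theorem~\ref{T:local}, let $a$ be continuous and supported sufficiently close to $0$. Then
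\[
\sup_x a(x)A(G_x)\le\|S_a\|<\infty .
\]
If the first inequality is strict, every extremizing sequence has a convergent subsequence.
\end{theorem}

For example, the last two theorems apply to any $k\ge3$ pairwise transverse Legendrian fibrations of a contact $3$-manifold, with $\sum p_j^{-1}=4/3$ and $3/2<p_j<\infty$. They also apply to convolution with a curve of nonvanishing torsion in $\R^d$, $d\ge3$, on the open critical edge. In that case the model is convolution with the moment curve.

\section{Related work}

\subsection*{Boundedness at endpoints.} Gressman \cite{Gr} proved restricted weak type bounds for polynomial data. Christ, Dendrinos, Stovall and Street \cite{CDSS} obtained the strong type for bilinear nilpotent polynomial data. Loomis--Whitney inequalities on various groups of step two are proved in \cite{FP,Zh,MZ}. We prove the bounds that we need, because we use them in a refined form.

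\subsection*{Extremizers.} The closest results are bilinear. Christ \cite{ChQ,ChE} treated convolution with the paraboloid, which in the plane is the first Heisenberg group with two generators. Biswas \cite{Bi} treated convolution with the moment curve. Our passage from quasi-extremal sets to balls, and from there to functions, follows the strategy of \cite{ChQ,CDSS}. Lemma~\ref{L:tight} is a concentration-compactness argument in the manner of Lions.

\subsection*{Other ingredients.} The proof of Lemma~\ref{L:ref} uses the central sets of \cite{TW} and Christ's polynomial approximation, as presented in \cite{St}. For the use of entropy in Brascamp--Lieb theory see \cite{CC}. Inequalities of the form \eqref{chain} below are familiar from work on the approximate tensorization of entropy, for instance \cite{GR}.

\section{Weak limits and the proof of Theorem~\ref{T:int}}

For $\bfj\in\{1,\dots,k\}^n$ and a multi-index $\beta$, put
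\begin{gather*}
\Psi_{\bfj,x}(t)=e^{t_nX_{j_n}}\cdots e^{t_1X_{j_1}}(x),\qquad J_{\bfj,x}=\det D\Psi_{\bfj,x},\\
m(\bfj)=\sum_ie_{j_i},\qquad \deg(\bfj,\beta)=\sum_i(1+\beta_i)e_{j_i}.
\end{gather*}
We call $(\bfj,\beta)$ \emph{active} at $x$ if $\partial^\beta J_{\bfj,x}(0)\ne0$.

\begin{lemma}\label{L:active}
$P\subset\operatorname{conv}\{\deg(\bfj,\beta):(\bfj,\beta)\text{ is active at }0\}+[0,\infty)^k$.
\end{lemma}

\begin{proof}
Fix $\xi\in(0,\infty)^k$ and $I$ with $\lambda_I(0)\ne0$, and let $\delta_j=s^{\xi_j}$. Proposition 2 of \cite{St} gives, for each small $s$, a sequence $\bfj$ such that the image of $\prod_i[-\delta_{j_i},\delta_{j_i}]$ under $\Psi_{\bfj,0}$ has measure $\gtrsim_{\xi,I}\delta^{\deg I}$. Expand $J_{\bfj,0}$ to high order and let $s\to0$. We find an active pair with $\xi\cdot\deg(\bfj,\beta)\le\xi\cdot\deg I$. Since $\xi$ is arbitrary, the lemma follows by separation.
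\end{proof}

\begin{defn}
The exponent $b$ has \emph{room} on an open set $U$ if there are pairs $(\bfj,\beta)$, active throughout $U$, and a convex combination $\bar m$ of their vectors $m(\bfj)$, such that $\bar m_j<b_j$ for all $j$.
\end{defn}

\begin{prop}\label{P:weak}
If $b$ has room on $U$, there is $\gamma>1$ with the following property. Let $\pi_j^\nu\to\pi_j$ in $C^2_{\rm loc}(U)$. Let the functions $F^\nu_j$ be uniformly bounded and constant on the fibres of $\pi_j^\nu$. If $(F_j^\nu)^{p_j/\gamma}\to F_j^{p_j/\gamma}$ weak-$*$, then
\[
\limsup_\nu\int a\prod_jF_j^\nu\le\int a\prod_jF_j\qquad\text{for all }0\le a\in L^1(U).
\]
\end{prop}

\begin{proof}
Choose $\lambda<1$ with $b':=\lambda b\ge\bar m$. Then $c':=b'/(|b'|-1)$ equals $\gamma c$ for some $\gamma>1$. Fix $\eps>0$ and put
\[
G_j^\nu=(F_j^\nu)^{p_j/\gamma}+\eps,\qquad G_j=F_j^{p_j/\gamma}+\eps,\qquad \rho^\nu=\prod_j(G_j^\nu)^{c_j'}\ge\prod_jF_j^\nu.
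\]
We pass to subsequences freely, and let $\rho$ be the weak-$*$ limit of $\rho^\nu$. It suffices to prove $\rho\le\prod G_j^{c_j'}$ almost everywhere. This will follow if, for every small cube $q$,
\begin{equation}\label{goal}
\int_q\rho\log\rho\le\sum_jc_j'\int_q\rho\log G_j .
\end{equation}

Divide $q$ into subcubes of side $r$. Let $\E_j^\nu$ be conditional expectation on $q$ given the subcube and the value of $\pi_j^\nu$, and define $\E_j$ likewise. Thus $\E_j^\nu h(x)$ is the average of $h(e^{tX_j^\nu}x)$ over the times $t=O(r)$ at which the curve lies in the subcube of $x$. Almost every fibre of $\pi_j$ meets the boundaries of the subcubes in a null set. Hence $\E^\nu_j\to\E_j$ strongly on $L^2(q)$, and by self-adjointness $\E_j^\nu\rho^\nu\rightharpoonup\E_j\rho$. Also $\E_j$ tends strongly to the identity as $r\to0$.

For one of the sequences $\bfj$ in the definition of room, let $T^\nu=\E^\nu_{j_1}\cdots\E^\nu_{j_n}$ and $T=\E_{j_1}\cdots\E_{j_n}$. We claim that for small fixed $r$,
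\begin{equation}\label{compact}
T^\nu\rho^\nu\to T\rho\quad\text{almost everywhere.}
\end{equation}
Indeed, $T^\nu h(x)=\int h(\Psi^\nu_{\bfj,x}(t))k^\nu_x(t)\,dt$ for a probability density $k_x^\nu$, and similarly for $T$. Each $\E_j$ preserves Lebesgue measure. So for almost every $x$, almost every limiting chain uses only nonexceptional fibres and interior points of subcubes. It follows that $k_x^\nu\to k_x$ almost everywhere on $\{k_x>0\}$, and therefore in $L^1$. Moreover $\Psi^\nu_{\bfj,x}\to\Psi_{\bfj,x}$ in $C^1$, and $J_{\bfj,x}\ne0$ almost everywhere near $0$, because one of its derivatives does not vanish. By local changes of variables, the images of the measures $k^\nu_x\,dt$ converge in total variation to an absolutely continuous measure. This proves \eqref{compact}.

Write $H(h)=\int_qh\log h$ and $\mathcal D(h\|g)=\int_qh\log(h/g)$. For a conditional expectation $\E$, Jensen's inequality gives
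\[
\mathcal D(h\|\E g)=\mathcal D(h\|\E h)+\mathcal D(\E h\|\E g)\le \mathcal D(h\|\E h)+\mathcal D(h\|g).
\]
By induction,
\begin{equation}\label{chain}
\mathcal D(\rho^\nu\|T^\nu\rho^\nu)\le\sum_jm_j(\bfj)\,\mathcal D(\rho^\nu\|\E_j^\nu\rho^\nu).
\end{equation}
Let $H_\infty=\lim H(\rho^\nu)$ and
\[
d_j=\lim\mathcal D(\rho^\nu\|\E^\nu_j\rho^\nu)=H_\infty-\lim H(\E_j^\nu\rho^\nu)\ge0 .
\]
Below, $o(1)$ refers to $r\to0$. Pass to the limit in \eqref{chain} using \eqref{compact}, and average over $\bfj$. Since $\bar m\le b'$,
\begin{equation}\label{defect}
H_\infty-H(\rho)\le\sum_jb_j'd_j+o(1).
\end{equation}

Next, integrate $s\log(s/t)\ge s-t$ with $s=\E_j^\nu\rho^\nu$ and $t=\rho G_j^\nu/G_j$. We have $\int(s-t)\to0$ and $\int s\log G_j^\nu=\int\rho^\nu\log G_j^\nu$. Hence
\[
\lim_\nu\int_q\rho^\nu\log G_j^\nu\le H_\infty-d_j-H(\rho)+\int_q\rho\log G_j+o(1).
\]
Multiply by $c_j'=(|c'|-1)b_j'$ and sum over $j$. The left side becomes $H_\infty$, so \eqref{defect} gives
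\[
H_\infty\le H_\infty-H(\rho)+\sum_jc_j'\int_q\rho\log G_j+o(1).
\]
This is \eqref{goal}.
\end{proof}

\begin{cor}\label{C:weak}
Let $b$ have room on $U$ and let $\pi^\nu_j\to\pi_j$ in $C^2_{\rm loc}$. Suppose that $\limsup_\nu\|f_j^\nu\|_{L^{p_j}(K)}\le1$ for every compact set $K$. Along a subsequence, there are $g_j$ with $\|g_j\|_{p_j}\le1$ such that
\[
\limsup_\nu\int a\prod_jh_j^\nu\circ\pi_j^\nu\le\int a\prod_jg_j\circ\pi_j
\]
whenever $h_j^\nu\le f_j^\nu$ are uniformly bounded and $a$ is bounded with compact support in $U$. If $\|f_j^\nu\|_{p_j}=\|g_j\|_{p_j}=1$, then $f_j^\nu\to g_j$ in $L^{p_j}$.
\end{cor}

\begin{proof}
Let $g_j^{p_j/\gamma}$ be a weak limit of $(f_j^\nu)^{p_j/\gamma}$ in $L^\gamma_{\rm loc}$. By the coarea formula, every weak-$*$ limit point of $(h_j^\nu\circ\pi_j^\nu)^{p_j/\gamma}$ is at most $(g_j\circ\pi_j)^{p_j/\gamma}$. Apply Proposition~\ref{P:weak}. The last assertion follows from the uniform convexity of $L^\gamma$.
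\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:int}]
By Lemma~\ref{L:active}, $b$ has room near $0$. The form remains bounded when one $p_j$ is decreased slightly. Therefore replacing each $f_j^\nu$ by $\min(f_j^\nu,R)$ changes $S_a(f^\nu)$ by $o(1)$ as $R\to\infty$, uniformly in $\nu$. Corollary~\ref{C:weak} gives
\[
\|S_a\|\le S_a(g)\le\|S_a\|\prod_j\|g_j\|_{p_j}.
\]
So each $g_j$ has norm one, and the convergence is strong.
\end{proof}

\section{Carnot--Carath\'eodory balls}

From now on we treat two settings together.
\begin{itemize}
\item[(I)] The setting of Theorem~\ref{T:group}. Here $V=G$, and $\Phi_{x,r}$ is dilation by $r$ followed by left translation by $x$.
\item[(II)] The setting of Theorem~\ref{T:local}. Here $G=G_0$, and $V$ is a small ball about $0$. All balls considered have centre in $V$ and radius $O(\operatorname{diam}V)$.
\end{itemize}
Write $F=F(G)$ and $\fa=\{\xi\in\R^k:\xi\cdot v\text{ is constant for }v\in F\}$. In (II), $\fa$ is spanned by $(1,\dots,1)$.

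\begin{lemma}\label{L:alg}
The following hold for the group $G$.
\begin{itemize}
\item[(a)] $D=\exp\fa$.
\item[(b)] The degrees of the active pairs lie in the affine hull of $F$, and their convex hull contains $F$.
\item[(c)] For each $j$ there is an active pair with $j_2=j$ and $\beta_2\ge1$.
\item[(d)] The exponent $b$ has room.
\end{itemize}
\end{lemma}

\begin{proof}
(a) If $\delta\in D$, its determinant equals $\delta^v$ for all $v\in F$, so $\log\delta\in\fa$. Conversely, let $\xi\in\fa$ and fix a basis $X_{w_1},\dots,X_{w_n}$. If $X_{w_l}$ occurs in the expansion of $X_w$, then exchanging them gives another basis. Thus $\xi\cdot\deg w=\xi\cdot\deg w_l$. So $\xi\cdot\deg$ defines a grading of the Lie algebra, and $e^\xi\in D$.

(b) For $\delta\in D$ we have $\delta(\Psi_{\bfj,0}(t))=\Psi_{\bfj,0}(\delta_{j_1}t_1,\dots,\delta_{j_n}t_n)$. Hence $\delta^{\deg(\bfj,\beta)}=\delta^b$ for each active pair, which by (a) is the first assertion. In particular these degrees have total $Q$, so the second assertion follows from Lemma~\ref{L:active}.

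(c) Choose $i$ with $[X_i,X_j]\ne0$. For $t\ne0$, the fields $X_i$, $X_j$ and $e^{-t\operatorname{ad}X_j}X_i$ are independent. So the chain map of the sequence $(i,j,i)$ has rank $3$ somewhere. If a chain map of length $l<n$ has rank $l$ somewhere, the generators cannot all be tangent to the resulting submanifold. One more flow then raises the rank. We obtain $\bfj=(i,j,i,\dots)$ with $J_{\bfj,0}\not\equiv0$. This polynomial vanishes when $t_2=0$.

(d) Since $b$ is relatively interior to $F$, (b) lets us write it as a convex combination of active degrees in which each pair from (c) has positive weight. The same combination of the $m(\bfj)$ is smaller than $b$ in every coordinate.
\end{proof}

Let $d$ be the Carnot--Carath\'eodory metric of the $X_j$, with balls $B(x,r)$. By the ball-box theorem \cite{NSW}, $\Phi_{x,r}^{-1}B(x,r)$ lies between two fixed cubes. Thus $|B(x,r)|\sim r^Q$.

Write $\bar x$ for the first-layer component of $x$ in (I), and for $x$ itself in (II). Then $|\bar x-\bar y|\lesssim d(x,y)$, the flows are uniformly Lipschitz in $\bar x$, and
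\[
|\overline{e^{tX_j}x}-\bar x|\sim d(e^{tX_j}x,x)\sim|t|.
\]

In (II) we take $V$ so small that points in a common fibre are joined by a short integral curve. We also require that, for each pair active on $G$, the map
\begin{equation}\label{resc}
t\mapsto\Phi_{x,r}^{-1}\Psi_{\bfj,x}(rt),\qquad|t|\le1,
\end{equation}
has a Jacobian whose $\beta$-th derivative at $0$ is bounded away from zero. The maps \eqref{resc} are bounded in every $C^N$. These pairs are then active for each $G_x$ and for the original fields. So $b$ has room for all of these data.

For $\delta\in D$, the \emph{box} $B=B(x;\delta)$ is $x\cdot\delta(B(0,1))$ in (I), and is $B(x,\delta_1)$ in (II). We have $|B|\sim\delta^b$ and
\[
|\pi_jB|\sim v_j(B):=\delta^b/\delta_j .
\]
The next lemma says that a single projection nearly determines a box.

\begin{lemma}\label{L:orth}
For every $j$:
\begin{itemize}
\item[(a)] $|\pi_jB(x,s)\cap\pi_jB(x',s)|\lesssim s^Q/d(x,x')$.
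\item[(b)] If $B=B(x;\delta)$ and $B'=B(x';\delta')$, then
\[
|\pi_jB\cap\pi_jB'|\lesssim e^{-\sigma|\log\delta-\log\delta'|}\big(v_j(B)v_j(B')\big)^{1/2}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Choose $i$ with $[X_i,X_j]\ne0$ on $G$.

(a) We may assume that $d(x,x')$ is a large multiple of $s$ and that the projections meet. Pick $y\in B(x,s)$ and $y'=e^{\tau X_j}y\in B(x',s)$, so that $|\tau|\sim d(x,x')$. If $z\in B(x,s)$ and $e^{tX_j}z\in B(x',s)$, a comparison of barred variables gives $|t-\tau|\lesssim s$. Therefore
\[
s\,|\pi_jB(x,s)\cap\pi_jB(x',s)|\lesssim|Z|,\qquad Z=B(y,Cs)\cap e^{-\tau X_j}B(y',Cs).
\]
For $z\in Z$, view the curve $t\mapsto e^{\tau X_j}e^{t|\tau|X_i}z$, $|t|\lesssim s/|\tau|$, in the chart $\Phi_{y',|\tau|}$. It stays near the origin. For $V$ small in (II), its velocity is close to the vector $e^{\mp\operatorname{ad}X_j}X_i$ of $G$, which has a nonzero coordinate in the second layer. That coordinate is $O(s^2/\tau^2)$ on $B(y',Cs)$. So each $X_i$-fibre of $Z$ has measure $O(s^2/|\tau|)$, and $|Z|\lesssim s^{Q+1}/|\tau|$.

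(b) In (II), use the smaller of the two projections. In (I), take a basis $Y_1=X_j,Y_2,\dots,Y_n$ of fields $X_w$, ordered by length. Parametrize $G/\exp(\R X_j)$ by $\exp(\sum_{l\ge2}y_lY_l)$. In these coordinates $\delta$ is diagonal, with eigenvalues $\delta_{(l)}$. Left translations add to each $y_l$ a polynomial in the earlier coordinates. By Fubini's theorem the intersection has measure
\[
\lesssim\prod_{l\ge2}\min(\delta_{(l)},\delta'_{(l)})
=\big(v_j(B)v_j(B')\big)^{1/2}\exp\Big(-\tfrac12\sum_{l\ge2}\big|\log(\delta_{(l)}/\delta'_{(l)})\big|\Big).
\]
It remains to check that $\delta$ is the identity if $\delta_{(l)}=1$ for all $l\ge2$. The eigenvectors $X_i$ and $[X_i,X_j]$ are not multiples of $X_j$. Thus $\delta_i=\delta_i\delta_j=1$, and $\delta$ fixes $Y_1$ as well.
\end{proof}

\section{The structure of quasi-extremals}

\begin{defn}
Let $\alpha\in(0,\infty)^k$. A set $\Omega\subset V$ is \emph{$\alpha$-thick} if $0<|\Omega|<\infty$ and $\sum_j\alpha_j|\pi_j\Omega|\le|\Omega|$.
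\end{defn}

The additive form of this condition lets it pass, with little loss, to one piece of a partition whose projections are nearly disjoint.

\subsection{Refining $\Omega$}
We begin with estimates that lose a small power of the ratio of scales.

\begin{lemma}\label{L:ref}
Let $\Omega\subset B(x,r)$ be $\alpha$-thick, let $\rho=\min\alpha_j$, and let $K\ge\max(1,r/\rho)$. For every $\eps>0$:
\begin{itemize}
\item[(a)] $|\Omega|\gtrsim_\eps K^{-\eps}\max_{v\in F}\alpha^v$.
\item[(b)] Some ball of radius $\lesssim_\eps K^\eps\rho^{1-Q}|\Omega|$ meets $\Omega$ in measure $\gtrsim_\eps K^{-\eps}\rho^Q$.
\end{itemize}
\end{lemma}

\begin{proof}
In this proof implicit constants depend on $\eps$, and exponents $C$ do not. We may assume that $\eps$ is small and that $K$ is large in terms of $\eps$. It suffices to obtain losses $K^{C\eps}$.

Let $(i_1,\dots,i_N)$ consist of a first block $\bfj$ belonging to an active pair of $G$, followed by all elements of $\{1,\dots,k\}^n$. Choose $\Omega_N\subset\Omega$ inside a ball of radius $K^{-\eps}r$, with $|\Omega_N|\gtrsim K^{-C\eps}|\Omega|$.

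Suppose that $\Omega_l$ has been defined and that $|\Omega_l|\gtrsim K^{-C\eps}|\Omega|$. Discard its $X_{i_l}$-fibres of less than half the average measure. Each remaining fibre is a set $A\subset\R$ with $|A|\gtrsim K^{-C\eps}\alpha_{i_l}$. Choose a dyadic interval $I$ maximizing $|A\cap I|/|I|^\eps$. Then $|I|\lesssim K^{-\eps}r$, and
\[
|A\cap I|\gtrsim|A|\,(|A|/r)^{\eps/(1-\eps)}\gtrsim K^{-C\eps}|A|.
\]
There are $O(\log K)$ possible lengths $|I|$. Keep the most popular one, $w_l$, and let $\Omega_{l-1}$ be the union of the corresponding sets $A\cap I$. Then $|\Omega_{l-1}|\gtrsim K^{-C\eps}|\Omega|$. For $y\in\Omega_{l-1}$, the set $\tau$ of times $t$ with $e^{tX_{i_l}}y\in\Omega_{l-1}$ satisfies
\begin{equation}\label{central}
\tau\subset[-w_l,w_l],\qquad|\tau|\gtrsim K^{-C\eps}\alpha_{i_l},\qquad|\tau\cap I'|\lesssim(|I'|/w_l)^\eps|\tau|
\end{equation}
for all intervals $I'$. Removing short intervals about its roots shows that a polynomial $\sum a_mt^m$ of bounded degree has modulus $\gtrsim\max_m|a_m|w_l^m$ on half of $\tau$.

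Let $(\bfj,\beta)$ be active on $G$, with $\bfj$ occupying positions $l+1,\dots,l+n$, and fix $x_0\in\Omega_0$. Starting at $x_0$, choose $t_1,\dots,t_n$ successively from the sets $\tau$ for these positions. The resulting chains end in $\Omega$. We claim that their endpoints fill a set of measure
\begin{equation}\label{fill}
\gtrsim K^{-C\eps}\alpha^{m(\bfj)}\prod_{i=1}^nw_{l+i}^{\beta_i}.
\end{equation}

Divide all times by $r$, and let $\Psi$ be the map \eqref{resc} based at $x_0$. The times are now $O(K^{-\eps})$. So $\Psi$ and its Jacobian $J$ differ from Taylor polynomials $\tilde\Psi$ and $\tilde J$, of degree depending on $\eps$, by any prescribed negative power of $K$ in $C^1$.

Let $P_i(t_1,\dots,t_i)$ be the coefficient of $t_{i+1}^{\beta_{i+1}}\cdots t_n^{\beta_n}$ in $\tilde J$. Thus $|P_0|\gtrsim1$ and $P_n=\tilde J$. For half of the available $t_i$ we have $|P_i|\gtrsim(w_{l+i}/r)^{\beta_i}|P_{i-1}|$. This gives a set $T$ of chains with
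\[
|T|\gtrsim K^{-C\eps}r^{-n}\alpha^{m(\bfj)},\qquad|J|\gtrsim\prod_i(w_{l+i}/r)^{\beta_i}\quad\text{on }T.
\]
In particular $|J|\ge\mu:=K^{-C}$ on $T$.

By the inverse function theorem, distinct solutions of $\Psi(t)=y$ in $T$ are $\gtrsim\mu$ apart. Take $\|\Psi-\tilde\Psi\|_{C^1}\le\mu^3$. Then each solution lies within $O(\mu^2)$ of a nondegenerate solution of $\tilde\Psi(t)=y$, and B\'ezout's theorem bounds their number. The area formula now gives \eqref{fill}. The powers of $r$ cancel, because $\Phi_{x_0,r}$ has Jacobian $\sim r^Q$ and $n+|\beta|=Q$.

Since $w_l\gtrsim K^{-C\eps}\alpha_{i_l}$, part (a) follows from \eqref{fill} and Lemma~\ref{L:alg}(b).

For (b), apply \eqref{fill} to the pairs in Lemma~\ref{L:alg}(c). For each $j$ we find $l>n$ with $i_l=j$ and
\[
w_l\lesssim K^{C\eps}\rho^{1-Q}|\Omega|.
\]
The sets $\Omega_0,\dots,\Omega_{n-1}$ lie in $\Omega_{l-1}$, so their $X_j$-fibres have diameter at most $w_l$. Hence the chains of the first block stay in a ball of the required radius. By \eqref{fill}, their endpoints have measure $\gtrsim K^{-C\eps}\rho^Q$.
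\end{proof}

\subsection{Shrinking the ball}
Lemma~\ref{L:orth}(a) allows us to remove these losses.

\begin{prop}\label{P:box}
Let $\Omega$ be $\alpha$-thick, with $|\Omega|\le M\alpha^b$ and $M\ge2$. There is a box $B=B(x;\delta)$ with
\[
|\log\delta-\log\alpha|\lesssim\log M,\qquad|\Omega\cap B|\gtrsim M^{-1}\alpha^b .
\]
\end{prop}

\begin{proof}
After halving $\alpha$, we may assume that $\Omega$ is bounded. Let $\log U$ be the distance from $\log\alpha$ to $\fa$. In (I), apply an automorphism so that a nearest point of $\fa$ is $0$. In both settings we then have $\max\alpha_j\le U^2\rho$, where $\rho=\min\alpha_j$. Since $b$ is relatively interior to $F$,
\begin{equation}\label{gain}
\max_{v\in F}\alpha^v\ge U^\sigma\alpha^b .
\end{equation}
Put $L=MU^{2Q}$, so that $|\Omega|\le L\rho^Q$ and $\max\alpha_j\le L\rho$.

\emph{Claim.} There are $\kappa>0$ and $C_0$ with the following property. Let $K\ge C_0L^{C_0}$ and $\frac12\le\lambda\le1$. If $\Omega'\subset\Omega$ is $\lambda\alpha$-thick and lies in a ball of radius $K\rho$, then it has a $(1-2K^{-\kappa})\lambda\alpha$-thick subset lying in a ball of radius $K^{1/2}\rho$.

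We choose $\kappa$ small in terms of $Q$. We then choose $C_0$ so large that $K^\kappa$ exceeds $L$ and all implicit constants. In the proof of the claim, $C$ depends only on $Q$.

A subset of $\Omega'$ of measure at least $K^{-\kappa}|\Omega'|$ is $K^{-\kappa}\lambda\alpha$-thick. By Lemma~\ref{L:ref}(b), some ball of radius $s=K^{C\kappa}\rho$ meets it in measure at least $K^{-C\kappa}\rho^Q$. Removing such balls one at a time, we cover all of $\Omega'$ except a set of measure $K^{-\kappa}|\Omega'|$ by at most $K^{C\kappa}$ balls of radius $s$.

Join two of these balls if their centres are within $K^{1/4}\rho$. The connected components cut out disjoint sets $\Omega'_m\subset\Omega'$, each inside a ball of radius $K^{1/2}\rho$. By Lemma~\ref{L:orth}(a),
\[
\sum_m|\pi_j\Omega_m'|\le|\pi_j\Omega'|+K^{C\kappa-1/4}\rho^{Q-1}.
\]
Lemma~\ref{L:ref}(a) gives $|\Omega'|\ge K^{-C\kappa}\rho^Q$. For small $\kappa$ it follows that
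\[
\sum_m\sum_j\lambda\alpha_j|\pi_j\Omega'_m|\le(1+K^{-\kappa})|\Omega'|\le\frac{1+K^{-\kappa}}{1-K^{-\kappa}}\sum_m|\Omega_m'| .
\]
One of the $\Omega'_m$ therefore proves the claim.

Iterate the claim until $K<C_0L^{C_0}$. Each value of $K$ is the square root of the previous one. So for large $C_0$ the product of the factors $1-2K^{-\kappa}$ is at least $\frac12$. We obtain an $\frac12\alpha$-thick set $\Omega'\subset\Omega$ in a ball of radius $K\rho$, where $1\le K\le C_0L^{C_0}$. Lemma~\ref{L:ref}(a) with $\eps$ small, together with \eqref{gain}, gives
\[
M\alpha^b\ge|\Omega'|\gtrsim K^{-\eps}U^\sigma\alpha^b\gtrsim M^{-1}U^{\sigma/2}\alpha^b .
\]
Thus $U$ and $K$ are $O(M^C)$. After the automorphism is undone, this ball is the required box.
\end{proof}

Taking $M=2$ shows that every $\alpha$-thick set has measure $\gtrsim\alpha^b$. Equivalently,
\begin{equation}\label{rwt}
|\Omega|\lesssim\prod_j|\pi_j\Omega|^{c_j}\qquad(\Omega\subset V).
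\end{equation}

\subsection{From sets to functions}

\begin{prop}\label{P:fun}
Let $W\subset V$ and $\|f_j\|_{p_j}\le1$. Then $S_{\mathbf 1_W}(f)\lesssim1$. If $S_{\mathbf 1_W}(f)\ge\eta>0$, there are a box $B$ with $|B\cap W|\sim_\eta|B|$ and sets $E_j\subset\pi_jB$ such that
\[
|E_j|\sim_\eta v_j(B),\qquad f_j\sim_\eta v_j(B)^{-c_j}\ \text{ on }E_j .
\]
\end{prop}

\begin{proof}
Using the decreasing rearrangement $f_j^*$, cover $\{f_j>0\}$ by disjoint sets $E_{j,l}$, $l\in\mathbb Z$, of measure at most $2^l$, on which $f_j\le f_j^*(2^l)$. The numbers $u_{j,l}=2^lf_j^*(2^l)^{p_j}$ satisfy $\sum_lu_{j,l}\lesssim1$. For $\bfl\in\mathbb Z^k$ put
\[
\Omega_\bfl=W\cap\bigcap_j\pi_j^{-1}E_{j,l_j},\qquad\eps_\bfl=2^{-c\cdot\bfl}|\Omega_\bfl|,\qquad S_\bfl=\int_{\Omega_\bfl}\prod_jf_j\circ\pi_j .
\]
Then $S_\bfl\le\eps_\bfl\prod u_{j,l_j}^{c_j}$, and $\eps_\bfl\lesssim1$ by \eqref{rwt}.

Fix a dyadic $\eps\lesssim1$, and consider only those $\bfl$ with $\eps/2<\eps_\bfl\le\eps$. Write $\ell=\log(2+1/\eps)$. Put $\alpha_j=2^{-l_j}|\Omega_\bfl|/2k$, so that $|\Omega_\bfl|\sim\eps^{1-Q}\alpha^b$. Every subset containing half of $\Omega_\bfl$ is $\alpha$-thick. By repeated use of Proposition~\ref{P:box}, half of $\Omega_\bfl$ is covered by $O(\eps^{-C})$ boxes with $|\log\delta-\log\alpha|\lesssim\ell$. These boxes have $v_j(B)\lesssim\eps^{-C}2^{l_j}$.

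Let $A_{j,\bfl}$ be the part of $E_{j,l_j}$ covered by their projections, and let $\gamma_{j,\bfl}=2^{-l_j}|A_{j,\bfl}|\le1$. By \eqref{rwt},
\begin{equation}\label{gam}
\eps\lesssim\prod_j\gamma_{j,\bfl}^{c_j}.
\end{equation}
In particular $\gamma_{j,\bfl}\gtrsim\eps^C$. If $l_j=l_j'$, then $|\log\alpha-\log\alpha'|\gtrsim|\bfl-\bfl'|$. So Lemma~\ref{L:orth}(b) gives
\[
|A_{j,\bfl}\cap A_{j,\bfl'}|\lesssim\eps^{-C}e^{-\sigma|\bfl-\bfl'|}|A_{j,\bfl}| .
\]
Split the indices with a given $l_j$ into $O(\ell^k)$ classes, each separated by a large multiple of $\ell$. Within a class, half of each $A_{j,\bfl}$ is disjoint from all the others. Hence
\[
\sum_{\bfl:\,l_j=l}\gamma_{j,\bfl}\lesssim\ell^k.
\]

Let $\theta=1/|c|<1$. By \eqref{gam} and H\"older's inequality,
\[
\sum_\bfl S_\bfl^\theta\lesssim\sum_\bfl\prod_j(u_{j,l_j}\gamma_{j,\bfl})^{\theta c_j}\le\prod_j\Big(\sum_\bfl u_{j,l_j}\gamma_{j,\bfl}\Big)^{\theta c_j}\lesssim\ell^k .
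\]
Let $S_*=\sup_{\bfl\in\mathbb Z^k}S_\bfl\lesssim1$. Summing over $\eps$, we obtain
\[
S_{\mathbf 1_W}(f)\lesssim\sum_\eps\ell^k\min(\eps,S_*)^{1-\theta}\lesssim S_*^{(1-\theta)/2}.
\]
This proves the first assertion.

Now suppose that $S_{\mathbf 1_W}(f)\ge\eta$. Then $S_\bfl\gtrsim_\eta1$ for some $\bfl$. We know that $|\Omega_\bfl|\lesssim2^{c\cdot\bfl}$ and that $f_j\lesssim2^{-c_jl_j}$ on $E_{j,l_j}$. So there is $\Omega\subset\Omega_\bfl$ with $|\Omega|\sim_\eta2^{c\cdot\bfl}$, on which $f_j\circ\pi_j\sim_\eta2^{-c_jl_j}$ for all $j$. Proposition~\ref{P:box} supplies a box with $v_j(B)\sim_\eta2^{l_j}$ and $|\Omega\cap B|\sim_\eta|B|$. By \eqref{rwt}, each $\pi_j(\Omega\cap B)$ has measure $\sim_\eta2^{l_j}$. Take $E_j$ to be a Borel subset of it of full measure.
\end{proof}

\section{Proofs of Theorems~\ref{T:group}, \ref{T:local} and~\ref{T:thr}}

\subsection{Concentration on one box}
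For $B=B(x;\delta)$, write $RB=B(x;R\delta)\cap V$. Define $f_j^{B,R}$ to be $f_j$ at those points of $\pi_j(RB)$ where $f_j\le Rv_j(B)^{-c_j}$, and to be zero elsewhere.

\begin{lemma}\label{L:tight}
Let $S^\nu$ be forms with uniformly bounded weights that vanish outside sets $W_\nu\subset V$. Suppose that $\|f^\nu_j\|_{p_j}=1$, and that $\|S^\nu\|$ and $S^\nu(f^\nu)$ both tend to $A>0$. Along a subsequence there are boxes $B^\nu$ with $|B^\nu\cap W_\nu|\sim|B^\nu|$ and
\[
\lim_{R\to\infty}\lim_{\nu\to\infty}\|f_j^\nu-(f_j^\nu)^{B^\nu,R}\|_{p_j}=0\qquad(1\le j\le k).
\]
\end{lemma}

\begin{proof}
Take $B^\nu$ from Proposition~\ref{P:fun}, and abbreviate the truncations to $f_j^{\nu,R}$. Pass to a subsequence along which $\lim_\nu\|f_j^{\nu,R}\|_{p_j}^{p_j}$ exists for each integer $R$. As $R\to\infty$ these limits increase to a number $\theta_j$, and $\theta_j>0$ by the choice of $B^\nu$. We must show that $\theta_j=1$.

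For $R'>R$ write $f_j^\nu=g_j+e_j+h_j$, where $g_j=f_j^{\nu,R}$ and $h_j=f_j^\nu-f_j^{\nu,R'}$. Expand $S^\nu(f^\nu)$ accordingly. For large $R$, the terms containing some $e_j$ are small in the limit $\nu\to\infty$, uniformly in $R'$.

For fixed $R$, we claim that a term containing both some $g_j$ and some $h_i$ tends to zero as $R'\to\infty$, uniformly in $\nu$. Suppose that such a term is at least $\eta$, and let $B'$ and $E_1,\dots,E_k$ be given by Proposition~\ref{P:fun}. In the rest of this paragraph, constants depend on $\eta$ and $R$. We have $E_j\subset\pi_jB'\cap\pi_j(RB^\nu)$, so $v_j(B')\lesssim v_j(B^\nu)$. The upper bound on $g_j$ gives the reverse inequality. By Lemma~\ref{L:orth}(b), the radii of $B'$ and $B^\nu$ are comparable. By Lemma~\ref{L:orth}(a), applied after an automorphism in (I), we get $B'\cap V\subset CB^\nu$. Thus $E_i\subset\pi_i(CB^\nu)$, and $0<h_i\lesssim v_i(B^\nu)^{-c_i}$ on $E_i$. This is impossible for large $R'$, and the claim follows.

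Letting $\nu$, $R'$ and $R$ tend to infinity in turn, we find
\[
1\le\prod_j\theta_j^{c_j}+\prod_j(1-\theta_j)^{c_j}.
\]
By H\"older's inequality, the $1/|c|$-th powers of these two products have sum at most one. Since $|c|>1$ and the first product is positive, it must equal one.
\end{proof}

The product $\prod_jf_j^{B,R}\circ\pi_j$, as a function on $V$, vanishes outside $CRB$. To see this, reduce to a ball of radius $r$, and choose $X_i$ and $X_j$ independent. If $e^{sX_i}x$ and $e^{tX_j}x$ both lie in $RB$, a comparison of barred variables gives $|s|+|t|\lesssim Rr$.

\begin{proof}[Proof of Theorem~\ref{T:group}]
Proposition~\ref{P:fun} gives $A(G)<\infty$. Apply Lemma~\ref{L:tight} to an extremizing sequence, and use symmetries to make every $B^\nu$ the unit ball. For fixed $R$, the truncations are uniformly bounded, and their product vanishes outside a fixed compact set. By Lemma~\ref{L:alg}(d) and Corollary~\ref{C:weak},
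\[
A(G)\le\int_G\prod_jg_j\circ\pi_j\le A(G)\prod_j\|g_j\|_{p_j}.
\]
So $\|g_j\|_{p_j}=1$ for each $j$, and $f_j^\nu\to g_j$ in norm.
\end{proof}

\subsection{Passing to the tangent group}
We now work in (II). Let $x^\nu\to x$ and $r_\nu\to0$, and put $\Phi^\nu=\Phi_{x^\nu,r_\nu}$. The fields $X_j^\nu=(\Phi^\nu)^*(r_\nu X_j)$ converge smoothly on compact sets to the generators $\hat X_j$ of $G_x$.

Choose a linear function $u_j$ of the first-layer coordinates with $\hat X_ju_j=1$. Identify $G_x/\exp(\R\hat X_j)$ with the hyperplane $N_j=\{u_j=0\}$. Let $\pi_j^\nu$ be projection to $N_j$ along the flow of $X_j^\nu$. On each compact set it is defined for large $\nu$, and it converges smoothly to the quotient map. Also
\[
\pi_j\circ\Phi^\nu=\iota_j^\nu\circ\pi_j^\nu,\qquad\iota_j^\nu:=\pi_j\circ\Phi^\nu|_{N_j}.
\]
For large $\nu$, the map $\iota^\nu_j$ is injective on any given compact set. Indeed, two points with the same image are joined by an $X_j^\nu$-curve of bounded length, along which $u_j$ is strictly monotone.

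The map $\Phi^\nu$ multiplies Haar measure by $r_\nu^Q(1+o(1))$. By the normalization $dx=dt\,dy$, the map $\iota_j^\nu$ multiplies the quotient measure by $r_\nu^{Q-1}(1+o(1))$. Thus the substitution
\begin{equation}\label{subst}
\tilde f_j=r_\nu^{(Q-1)c_j}f_j\circ\iota_j^\nu
\end{equation}
preserves $L^{p_j}$ norms over compact sets up to a factor $1+o(1)$. Since $(Q-1)|c|=Q$, it does the same for the integral of the product.

We draw two conclusions. Let $a$ be continuous.

First, apply \eqref{subst} in reverse to continuous, compactly supported functions on the $N_j$. This shows that
\begin{equation}\label{lower}
\|S_{a\mathbf 1_W}\|\ge a(x)A(G_x)\quad\text{for every neighbourhood $W$ of $x$.}
\end{equation}

Second, suppose in Lemma~\ref{L:tight} that the weights are at most $a$ and that $B^\nu=B(x^\nu,r_\nu)$. For fixed $R$, the truncations become uniformly bounded under \eqref{subst}, and their product is carried by a fixed compact set. Since $b$ has room for $G_x$, Corollary~\ref{C:weak} applies to the maps $\pi_j^\nu$. It gives $\limsup_\nu S^\nu(f^{\nu,R})\le a(x)A(G_x)$. Letting $R\to\infty$, we obtain
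\begin{equation}\label{upper}
A\le a(x)A(G_x).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T:local}]
Let $W_\nu=\{|x|<1/\nu\}$. By Proposition~\ref{P:fun}, the norms of $S_{\mathbf 1_{W_\nu}}$ decrease to a finite limit $A$. By \eqref{lower}, $A\ge A(G_0)>0$. Choose normalized $f^\nu$ with $S_{\mathbf 1_{W_\nu}}(f^\nu)\to A$, and apply Lemma~\ref{L:tight}. Since $|B^\nu\cap W_\nu|\sim|B^\nu|$, the balls $B^\nu$ shrink to $0$. Then \eqref{upper} gives $A\le A(G_0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:thr}]
The two inequalities follow from \eqref{lower} and Proposition~\ref{P:fun}. Suppose that the first is strict, and apply Lemma~\ref{L:tight} to an extremizing sequence. By \eqref{upper}, the radii of the balls $B^\nu$ are bounded below. So for each $R$ the truncations are uniformly bounded. Since $b$ has room for the original fields, Corollary~\ref{C:weak} gives $\|S_a\|\le S_a(g)$. As before, this forces $\|g_j\|_{p_j}=1$ and convergence in norm.
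\end{proof}

\begin{thebibliography}{99}

\bibitem{Bel} A. Bella\"iche, \emph{The tangent space in sub-Riemannian geometry}, Progr. Math. 144, Birkh\"auser, 1996.

\bibitem{BBBCF} J. Bennett, N. Bez, S. Buschenhenke, M. Cowling and T. Flock, \emph{On the nonlinear Brascamp--Lieb inequality}, Duke Math. J. 169 (2020).

\bibitem{BCCT} J. Bennett, A. Carbery, M. Christ and T. Tao, \emph{The Brascamp--Lieb inequalities: finiteness, structure and extremals}, Geom. Funct. Anal. 17 (2008).

\bibitem{Bi} C. Biswas, \emph{Existence of extremizers for a model convolution operator}, preprint, 2017.

\bibitem{CC} E. Carlen and D. Cordero-Erausquin, \emph{Subadditivity of the entropy and its relation to Brascamp--Lieb type inequalities}, arXiv:0710.0870.

\bibitem{CCC} M. Christ, \emph{Convolution, curvature, and combinatorics: a case study}, Int. Math. Res. Not. (1998).

\bibitem{ChQ} M. Christ, \emph{Quasiextremals for a Radon-like transform}, preprint, 2011.

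\bibitem{ChE} M. Christ, \emph{On extremals for a Radon-like transform}, preprint, 2011.

\bibitem{CDSS} M. Christ, S. Dendrinos, B. Stovall and B. Street, \emph{Endpoint Lebesgue estimates for weighted averages on polynomial curves}, arXiv:1710.07688.

\bibitem{FP} K. F\"assler and A. Pinamonti, \emph{Loomis--Whitney inequalities in Heisenberg groups}, arXiv:2104.06684.

\bibitem{GR} L. Gao and C. Rouz\'e, \emph{Complete entropic inequalities for quantum Markov chains}, Arch. Ration. Mech. Anal. 245 (2022).

\bibitem{Gr} P. Gressman, \emph{$L^p$-improving properties of averages on polynomial curves and related integral estimates}, Math. Res. Lett. 16 (2009).

\bibitem{Jean} F. Jean, \emph{Control of nonholonomic systems: from sub-Riemannian geometry to motion planning}, Springer, 2014.

\bibitem{MZ} S.-C. Mao and Y. Zhang, \emph{Loomis--Whitney inequalities on Reiter--Heisenberg groups}, arXiv:2609.10091.

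\bibitem{NSW} A. Nagel, E. M. Stein and S. Wainger, \emph{Balls and metrics defined by vector fields I}, Acta Math. 155 (1985).

\bibitem{St} B. Stovall, \emph{$L^p$ improving multilinear Radon-like transforms}, Rev. Mat. Iberoam. 27 (2011); numbering as in arXiv:1710.07673.

\bibitem{TW} T. Tao and J. Wright, \emph{$L^p$ improving bounds for averages along curves}, J. Amer. Math. Soc. 16 (2003).

\bibitem{Zh} Y. Zhang, \emph{Loomis--Whitney inequalities on corank $1$ Carnot groups}, arXiv:2402.02749.

\end{thebibliography}

\end{document}
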